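\documentclass[12pt]{article}
\usepackage[a4paper, margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
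\newcommand{\D}{\mathcal{D}}
\newcommand{\1}{\mathbf{1}}

\begin{document}
\title{Fusion Rules of VOAs over Fields of Prime Characteristic and Their Frobenius Lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the fusion rules of a strongly rational vertex algebra of odd characteristic $p$ obey an arithmetic constraint: the $p$-th power map of the fusion ring lifts to a ring homomorphism with nonnegative coefficients. We deduce that if a strongly rational vertex operator algebra over $\BC$ stays simple modulo a large prime $p$, then $p$ splits completely in the field generated by the squares of its Frobenius--Perron dimensions. Thus the good reduction at almost all primes expected by Dong and Ren is possible only for weakly integral vertex operator algebras. The same construction shows that a braided fusion category with finite braid group images is weakly integral, which is one direction of the property F conjecture of Naidu and Rowell.
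\end{abstract}

\section{Introduction}

Borcherds' definition of a vertex algebra \cite{B86} makes sense in any characteristic, and vertex algebras over finite fields were put to use in modular moonshine \cite{BR}. Their representation theory was begun by Dong and Ren \cite{DR1}, \cite{DR2}, and integral forms were studied by Dong and Griess \cite{DG}. Li and Mu \cite{LM1} found that a Heisenberg vertex algebra of prime characteristic is not simple, and that its simple quotients are rational with a single irreducible module. Affine, Virasoro and framed vertex algebras were then treated in \cite{JLM} and \cite{DLR}. Recently Griffin \cite{Gr1}, \cite{Gr2} developed Zhu algebras and conformal blocks in arbitrary characteristic.

A basic problem is to compare the rational vertex algebras of characteristic $p$ with those of characteristic zero. Dong and Ren \cite{DR2} proved that $L(\frac12,0)$ has a simple and rational reduction modulo every odd prime other than $7$. They suspected that every rational vertex operator algebra behaves in this way outside a finite set of primes. On the other hand, Lai \cite{Lai} found reducible Weyl modules for affine Lie algebras at primes that need not be small. In this paper we give a general obstruction, which depends only on the fusion rules.

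Here is a more precise description of the results. Let $V$ be a strongly rational vertex algebra (Definition \ref{dsr}) over an algebraically closed field of characteristic $p>2$, with fusion ring $K$. Let $\mathsf{R}_p$ be the ring of $\BZ/p\BZ$-modules in characteristic $p$, taken modulo free modules. We construct a ring homomorphism
$$\Fr\colon K\longrightarrow K\otimes\mathsf{R}_p$$
which has nonnegative coefficients and lifts the $p$-th power map (Theorem \ref{tfrob}). Positivity makes this a strong condition. Let $d$ be the Frobenius--Perron dimension, and set
\begin{equation}\label{efield}
E(K)=\BQ\bigl(d(N)^2\mid N\text{ irreducible}\bigr).
\end{equation}
If $K/pK$ is reduced, the existence of $\Fr$ forces $p$ to split completely in $E(K)$.

Now let $V$ be a strongly rational vertex operator algebra over $\BC$ with a finitely generated integral form. We prove that for large $p$ the reduction of $V$ is simple if and only if it is rational, and that this can happen only if $p$ splits completely in $E(K)$ (Theorem \ref{tmain}). Consequently, the expectation of Dong and Ren fails on a set of primes of density at least $\frac12$, unless $V$ is \emph{weakly integral}, that is, unless every $d(N)^2$ is an integer.

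The construction also has a consequence purely in characteristic zero. Naidu and Rowell \cite{NR} conjectured that a braided fusion category has finite braid group images (\emph{property F}) if and only if it is weakly integral. Green and Nikshych \cite{GrN} proved finiteness for weakly group-theoretical categories. We prove that finiteness, even on three strands only, implies weak integrality (Theorem \ref{tF}). In Theorems \ref{tmain} and \ref{tF} we establish necessary conditions; we do not prove their converses.

The map $\Fr$ is modelled on Ostrik's Frobenius functor for \emph{symmetric} tensor categories \cite{Os}, which is built from the cyclic permutation of $p$ tensor factors. Discarding free modules over a cyclic group is also the mechanism of \cite{BR}. For a braided category this construction is not multiplicative in general. Our main observation is that in characteristic $p$ one can insert $p$ copies of a module at the points of $\BF_p$, so that the cyclic permutation becomes a translation. Two such clusters, at $\BF_p$ and at $z+\BF_p$, keep their symmetry for all $z$. They are interleaved as $z\to0$ and far apart as $z\to\infty$, and comparing these two limits gives multiplicativity.

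Section 2 collects basic facts on modules and changes of coordinate. Section 3 treats intertwining maps and their factorization. The Frobenius lift is constructed in Section 4. It is applied to reductions modulo primes in Section 5, and to braid group images in Section 6.

\section{Basics}

In Sections 2--4, $\BF$ is an algebraically closed field of characteristic $p>2$. Vertex algebras and modules are as in \cite{LM1}; a module carries no grading unless we say so. Our vertex algebras are graded,
$$V=\bigoplus_{n\ge0}V_n,\qquad V_0=\BF\1,\qquad\dim V_n<\infty,$$
and the mode $u_n$ has degree $\wt u-n-1$. Set $V_+=\bigoplus_{n>0}V_n$. For a module $M$ and $k\ge1$, let $C_k(M)$ be the span of the vectors $u_{-n}m$ with $u\in V_+$, $m\in M$, $n\ge k$. We call $V$ \emph{$C_2$-cofinite} if for some $h$ we have $V_n\subset C_2(V)$ for all $n>h$. We call $V$ \emph{rational} if every $\BN$-graded module is a direct sum of irreducible graded modules.

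The following lemma is well known over $\BC$ (see \cite{GN}, \cite{Bu}; cf.\ \cite{Gr2}). It holds, with the same proof, over a Noetherian base ring, with ``finitely generated'' in place of ``finite-dimensional''.

\begin{lemma}\label{lfinite}
Let $V$ be $C_2$-cofinite and let $M$ be a finitely generated $\BZ$-graded module. Then the grading of $M$ is bounded below, and the spaces $M_n$ and $M/C_k(M)$ are finite-dimensional.
\end{lemma}

\begin{proof}
Filter $M$ by the spans of the vectors $u^1_{n_1}\cdots u^s_{n_s}m$, where $m$ is one of the generators and $\sum\wt u^i\le j$. By the commutator formula, the modes induce commuting operators on $\gr M$. Let $u(z)$ be the series induced by $Y(u,z)$. The iterate formula gives $(u_{-1}v)(z)=u(z)v(z)$, and $u(z)=0$ for homogeneous $u\in C_2(V)$. So $\gr M$ is generated by the modes of a basis of $V_1+\cdots+V_h$, and $u(z)^{h+1}=0$ for each $u$ in this basis.

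For large $n$, the mode $u_n$ kills the generators and hence all of $\gr M$. Thus $u(z)$ is a nilpotent Laurent series over a commutative ring, so its coefficients are nilpotent. Only finitely many of these coefficients have degree below any given bound. All the assertions follow.
\end{proof}

For $j\ge0$, let $P_j$ be the universal $\BN$-graded module generated by a vector of degree $j$. The homomorphisms of degree zero from $P_j$ to an $\BN$-graded module $W$ correspond to the elements of $W_j$. The module $P_j$ is defined by generators and relations over any base ring, and its formation commutes with base change.

Let $\mathcal{A}ut$ be the group scheme of series $\rho(s)=a_1s+a_2s^2+\cdots$ with $a_1$ invertible. For a function $g(z)$, write $g_z(s)=g(z+s)-g(z)$. A \emph{quasi-conformal structure} on $V$ is a rational representation $U$ of $\mathcal{A}ut$ on $V$ such that $U(\rho)\1=\1$, the element $U(as)$ acts on $V_n$ as $a^n$, and
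\begin{equation}\label{ehuang}
U(\rho)Y(u,z)U(\rho)^{-1}=Y\bigl(U(\rho_z)u,\rho(z)\bigr).
\end{equation}
By Huang's change of coordinate formula, every vertex operator algebra over $\BC$ has such a structure (see \cite{Hu1}, \cite[Chapter 6]{FBZ}).

A \emph{section} is a finite sum of expressions $\xi=u\otimes f(z)\,dz$ with $u\in V$. It acts on a module by $\Res_zf(z)Y(u,z)$. Under a substitution $z'=g(z)$ it becomes $g_*\xi=U(g_z)u\otimes f(z)\,dz$, rewritten in terms of $z'$. So \eqref{ehuang} says that $U(\rho)\,\xi\,U(\rho)^{-1}=\rho_*\xi$ on $V$.

For a module $M$, the formula
$$Y^g(u,z)=Y\bigl(U(g_z)u,g(z)\bigr)$$
defines a module $M^g$. Indeed, weak commutativity is inherited, and weak associativity follows from \eqref{ehuang} and $(g_z)_s=g_{z+s}$. We use this in three cases:
\begin{itemize}
\item for $g\in\mathcal{A}ut(R)$, where $R$ is a commutative $\BF$-algebra;
\item for \emph{infinitesimal substitutions}, that is, for $g\in R((z))$ congruent to $z$ modulo the maximal ideal of an Artin local $\BF$-algebra $R$;
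\item for $g=1/z$, where the transposed operators define the contragredient $M'$ of a graded module (cf.\ \cite{LM2}).
\end{itemize}
We call $V$ \emph{self-dual} if $V\cong V'$ as graded modules.

\begin{definition}\label{dsr}
A vertex algebra is \emph{strongly rational} if it is quasi-conformal, self-dual, $C_2$-cofinite and rational.
\end{definition}

From now until the end of Section 4, $V$ is strongly rational. Since $V$ is generated by $V_0$, it is an irreducible module.

\begin{lemma}\label{lregular}
There are finitely many irreducible $V$-modules. Each has an $\BN$-grading with finite-dimensional homogeneous subspaces, and every $V$-module is completely reducible.
\end{lemma}

\begin{proof}
Let $w$ be a vector of a module. Let $\widetilde M_j$ be the span of the vectors $u_nw$ with $\wt u-n-1=j$. By weak associativity, the external direct sum $\bigoplus_j\widetilde M_j$ is a cyclic graded module, and it maps onto the submodule generated by $w$. By Lemma \ref{lfinite} it is bounded below, so it is completely reducible. Finally, each irreducible module is a quotient of $P_0$, and $(P_0)_0$ is finite-dimensional.
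\end{proof}

We grade each irreducible module so that its lowest degree is $0$. Let $\CC$ be the category of finite direct sums of irreducible modules; all its morphisms have degree zero. For $M\in\CC$, set $\overline M=\prod_nM_n$.

Complete reducibility provides two kinds of operators. First, let $M$ be irreducible and let $g$ be an infinitesimal substitution over $R$. Then $M^g$ is a direct sum of copies of $M$. So there is an $R$-linear isomorphism of $V$-modules
\begin{equation}\label{eUM}
U_M(g)\colon M\otimes R\longrightarrow M^g,
\end{equation}
which is unique up to a scalar in $R^\times$.

Second, let $M\in\CC$. The twist of $M\otimes\BF[a]$ by $s/(1-as)$ is a graded module, with $\deg a=1$. There is a unique homomorphism of degree zero from $M$ to this module which is the identity at $a=0$. We denote it by $e^{aL_1}$. By uniqueness it is functorial in $M$, and $e^{aL_1}e^{bL_1}=e^{(a+b)L_1}$. The transpose of $e^{aL_1}$ on $M'$ is an operator $e^{a\D}=\sum_{n\ge0}a^n\D^{(n)}$ on $\overline M$, which satisfies
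\begin{equation}\label{etranslation}
e^{a\D}Y(u,z)e^{-a\D}=Y(u,z+a).
\end{equation}

\section{Intertwining maps and their factorization}

Let $\BK$ be a field containing $\BF$, and let $x=(x_1,\dots,x_r)$ be distinct elements of $\BK$. Let $M_1,\dots,M_r,Y\in\CC$, and set $M=\bigotimes M_i$. Consider a section $u\otimes f\,dz$, where the rational function $f$ has poles only at the $x_i$ and at $\infty$. It acts on $M\otimes\BK$ by the sum of its expansions in $z-x_i$. It acts on $\prod_n(Y_n\otimes\BK)$ by its expansion in $z^{-1}$.

An \emph{intertwining map} is a linear map $\psi$ from the first of these spaces to the second which commutes with all such sections. We write $I_\BK(M;x;Y)$ for the space of intertwining maps, and omit $\BK$ when $\BK=\BF$. Equivalently, $\psi$ is a conformal block on the projective line with $Y'$ inserted at $\infty$.

The gradings and the operators $e^{aL_1}$ let M\"obius transformations act on conformal blocks. In particular, if $\psi$ is an intertwining map at $x$, then $e^{a\D}\psi$ is one at $x+a$, and $\lambda^{\deg}\,\psi\,\lambda^{-\deg}$ is one at $\lambda x$.

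\begin{lemma}\label{lbounded}
The space $I_\BK(M;x;Y)$ is finite-dimensional, and its formation commutes with extension of $\BK$. Suppose that $\BK=\BF((t))$ and that $(x_i-x_j)^{-1}\in\BF[[t]]$ for $i\ne j$. Then for each $\psi$ and each $y'\in Y'$, the $t$-adic valuations of the elements $\langle y',\psi(m)\rangle$, $m\in M$, are bounded below.
\end{lemma}

\begin{proof}
Using the sections $u\otimes z^ndz$ with $n\ge\wt u$, we see that $\psi$ is determined by its component in $Y_0$.

For $u\in V_+$ and $k\ge1$, the section $u\otimes(z-x_i)^{-k}dz$ raises degrees in $\overline Y$. It expresses $\langle y',\psi(\cdots\otimes u_{-k}m_i\otimes\cdots)\rangle$ through terms of two kinds. In the first kind, $y'$ is unchanged, the vector in $M$ has smaller degree, and the coefficients are polynomials in the $(x_j-x_i)^{-1}$. In the second kind, $y'$ is replaced by a vector of smaller degree, and the coefficients are polynomials in $x_i$ of degree at most $\deg y'$. Each $M_i/C_1(M_i)$ is finite-dimensional, so the lemma follows by induction on the two degrees.
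\end{proof}

Now let the points $x_i$ lie in $\BF$. Let $\mathfrak L_k$ be the span of the above sections with $f=O(z^{-k})$ at $\infty$. The same induction, using the sections $u\otimes(z-x_i)^{-n}dz$ with $n\ge k$, shows that $M/\mathfrak L_kM$ is finite-dimensional. Let $\CS\subset M^*$ be the space of functionals that vanish on $\mathfrak L_kM$ for some $k$. The next lemma is the usual construction of the dual fusion product (cf.\ \cite{Li}, \cite{GZ}).

\begin{lemma}\label{lfusion}
There is a module $Z\in\CC$ with $Z'=\CS$ such that the evaluation map $\pi\colon M\to\overline Z$ is an intertwining map. Composition with $\pi$ gives $\Hom(Z,Y)\cong I(M;x;Y)$.
\end{lemma}

\begin{proof}
Let a section $\xi$ act on functionals by $\varphi\mapsto-\varphi\circ\xi$. By the commutator formula this action preserves $\CS$. It extends by continuity to sections whose coefficients are Laurent series in $1/z$, and so it defines vertex operators on $\CS$ in the coordinate $1/z$.

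Fix $\varphi\in\CS$, $u\in V$ and $m\in M$. We obtain a Laurent series at $\infty$, and the series $\varphi(Y(u,z-x_i)m)$ at each $x_i$, where the vertex operator acts on the $i$-th factor. The sum of their residues against any admissible $f\,dz$ is zero. By the converse of the residue theorem, they are expansions of a single rational function.

Apply this twice, and use weak commutativity and associativity in $M_1$. It follows that $\varphi(Y(u,z-x_1)Y(v,w-x_1)m)$ is the expansion of a rational function. This function is symmetric in $(u,z)$ and $(v,w)$, it has poles only along $z=w$ and at the marked points, and its expansion along $z=w$ is given by $Y(u,z-w)v$. Expanding at $\infty$ instead, we get weak commutativity and weak associativity for $\CS$. Thus $\CS$ is a module.

By construction, $\Hom(Y',\CS)=I(M;x;Y)$. So $\CS\in\CC$ by Lemmas \ref{lregular} and \ref{lbounded}, and we take $Z=\CS'$.
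\end{proof}

Consider $r$ clusters of modules. For $1\le l\le r$, let $M^l$ be a tensor product of modules placed at distinct points $a^l_1=0,\,a^l_2,\dots$ of $\BF$. Let $\CS_l$, $Z_l$, $\pi_l$ be the corresponding objects of Lemma \ref{lfusion}. Let $b_1,\dots,b_r\in\BF$ be distinct, and set $\BK=\BF((t))$.

\begin{proposition}\label{pfactor}
The map $B\mapsto B\circ(\pi_1\otimes\cdots\otimes\pi_r)$ is an isomorphism
$$I_\BK\Bigl(\bigotimes Z_l;\ (b_l/t);\ Y\Bigr)\longrightarrow I_\BK\Bigl(\bigotimes M^l;\ (b_l/t+a^l_i);\ Y\Bigr).$$
\end{proposition}

\begin{proof}
Set $\mathcal T=(\CS_1\otimes\cdots\otimes\CS_r)((t))$. An element of $\mathcal T$ can be evaluated both on $\bigotimes Z_l$ and on $\bigotimes M^l$, and either evaluation determines it. We first show that both sides consist of linear maps $Y'\to\mathcal T$.

By dilation, the left side is spanned over $\BK$ by the maps $t^{-\deg}B_0\,t^{\deg}$, where $B_0$ is an intertwining map over $\BF$ at the points $b_l$. Pairing such a map with $y'\in Y'$ gives an element of $\mathcal T$.

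Now let $\psi$ belong to the right side, and fix $y'$. By Lemma \ref{lbounded}, $\langle y',\psi(\cdot)\rangle$ takes values in $t^{-c}\BF[[t]]$ for some $c$. Let $\xi\in\mathfrak L_k$ be a section for the $l$-th cluster, written in the coordinate $z-b_l/t$. At the other clusters, the coefficients of $\xi$ lie in $t^k\BF[[t]]$. For large $k$, the transpose of $\xi$ kills $y'$. Hence the coefficient of $t^j$ in $\langle y',\psi(\cdot)\rangle$ vanishes on $\mathfrak L_kM^l$ in the $l$-th factor, as soon as $k$ is large compared with $j$. The spaces $M^l/\mathfrak L_kM^l$ are finite-dimensional, so this coefficient lies in $\bigotimes\CS_l$.

It remains to compare the two intertwining conditions on a map $Y'\to\mathcal T$. Let $\xi$ have poles only at the centers $b_l/t$ and at $\infty$. Near the $l$-th cluster, $\xi$ is a Laurent series in $t$ whose coefficients are Laurent polynomials in $z-b_l/t$. These coefficients commute with $\pi_l$. So the two conditions agree for such $\xi$.

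The remaining sections are spanned by the $u\otimes(z-b_l/t-a)^{-n}dz$ with $a=a^l_i$. Expand such a section in powers of $(z-b_l/t)^{-1}$. The expansion is finite on each vector of $\CS_l$ and of $Y'$, and it converges $t$-adically at the other clusters. So these sections impose no further condition.
\end{proof}

Write $M\boxtimes N$ for the module $Z$ attached to $M\otimes N$ at the points $(0,1)$. Let $K(V)$ be the free abelian group on the irreducible modules, with the product $[M][N]=[M\boxtimes N]$. By a \emph{fusion ring} we mean a commutative ring with a finite $\BZ$-basis containing $1$, whose structure constants are nonnegative, and which is transitive: for basis elements $M$ and $Y$, there is a basis element $N$ such that $Y$ occurs in $MN$.

\begin{corollary}\label{cring}
$K(V)$ is a fusion ring with unit $[V]$. For irreducible $Y$ and distinct points $x_i\in\BF$, the dimension of $I(M_1\otimes\cdots\otimes M_n;x;Y)$ is the coefficient of $[Y]$ in $[M_1]\cdots[M_n]$.
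\end{corollary}

\begin{proof}
We may assume that $x_1=0$. Composing with $e^{t\D}$ in the last factor moves $x_n$ to $x_n+t$. By Lemma \ref{lbounded}, this operation is invertible over $\BF((t))$. So the dimension equals its value for transcendental $x_n$. We compute this value from Proposition \ref{pfactor}, with the two clusters $\{x_1,\dots,x_{n-1}\}$ and $\{1/t\}$. By induction it is the coefficient of $[Y]$ in $(\cdots([M_1][M_2])\cdots)[M_n]$. The ordering of the factors was arbitrary, so the product is commutative and associative.

By M\"obius covariance, the coefficient of $[Y]$ in $[M][N]$ is symmetric in $M$, $N$, $Y'$. Homomorphisms $V\to\CS$ correspond to the vectors of $\CS$ killed by all nonnegative modes, and these are the conformal blocks with nothing inserted at $\infty$. Hence the three-point blocks for $V,N,Y'$ are the two-point blocks for $N,Y'$, which form the space $\Hom(N,Y)$. This shows that $[V]$ is the unit. Since $V\cong V'$, it also shows that $[V]$ occurs in $[M'][M]$. Therefore $[M][Y']\ne0$, and transitivity follows from the symmetry.
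\end{proof}

We need one more identity. Over $\BC$ it comes from the conformal vector, but here it has to hold for all the divided powers $\D^{(n)}$.

\begin{proposition}\label{pward}
For every $B\in I(M\otimes N;(0,1);Y)$ we have
$$e^{\delta\D}B=B\circ(e^{\delta\D}\otimes e^{\delta\D})$$
as power series in $\delta$.
\end{proposition}

\begin{proof}
We may assume that $M,N,Y$ are irreducible and that $H=I(M\otimes N;(0,1);Y)$ is nonzero. Let $A=\BF[z,z^{-1},(z-1)^{-1}]$. For an Artin local $\BF$-algebra $R$, consider the substitutions $g\in A\otimes R$ that are congruent to $z$ modulo the maximal ideal. They form a group $\Gamma(R)$. Such a $g$ permutes the sections, and it is an infinitesimal substitution at each of the points $0,1,\infty$. The operators \eqref{eUM} for $M$, $N$ and $Y'$ therefore define homomorphisms $\rho\colon\Gamma(R)\to\mathrm{PGL}(H\otimes R)$, natural in $R$. We claim that $\rho$ is trivial.

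Suppose not. For $f_1,\dots,f_n\in A$, the element $\rho(z+\sum\epsilon_if_i)$ is a power series in the $\epsilon_i$. Let $q\ge1$ be the smallest degree of a nonconstant term that occurs for some choice of the $f_i$. The terms of degree $q$ define a nonzero homogeneous polynomial map $\theta\colon A\to\mathfrak{pgl}(H)$. Composition of substitutions agrees with addition to first order, so $\theta$ is additive. Hence $q$ is a power of $p$, and $\mathfrak a=\ker\theta$ is a proper subspace of $A$ of finite codimension.

Let $f\in\mathfrak a$ and $\phi\in A$. Conjugating $z+\epsilon f$ by $z+\delta\phi$ gives a substitution
$$z+\epsilon\sum_k\delta^kf_k+O(\epsilon^2).$$
The coefficient of $\epsilon^q$ in its image under $\rho$ is $\sum_k\delta^{kq}\theta(f_k)$, and this must vanish. So every $f_k$ lies in $\mathfrak a$. For $\phi=1$ we have $f_k=\pm\partial^{(k)}f$, so $\mathfrak a$ is stable under all Hasse derivatives. In general $f_1=\phi'f-\phi f'$, so $\mathfrak a$ contains $\{\phi,f\}=\phi f'-\phi'f$.

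Choose $f\ne0$ such that $f$ and $zf$ both lie in $\mathfrak a$. Then
$$2\phi f=\{\phi,zf\}-\{z\phi,f\}\in\mathfrak a\qquad\text{for all }\phi\in A.$$
So the largest ideal of $A$ contained in $\mathfrak a$ is nonzero. By the Leibniz rule this ideal is stable under Hasse derivatives. It contains a nonzero polynomial, hence a nonzero constant. Thus $\mathfrak a=A$, a contradiction, and the claim follows.

Taking $g=z+\delta$, we find that the two sides of the required identity differ by a scalar $c(\delta)\in1+\delta\BF[[\delta]]$. We have $c(\delta+\delta')=c(\delta)c(\delta')$, so $c(\delta)^p=1$. Therefore $c(\delta)=1$.
\end{proof}

\section{The Frobenius lift of a fusion ring}

Let $G$ be the additive group of $\BF_p$. Let $\mathsf R_p$ be the ring of finite-dimensional $\BF[G]$-modules under direct sum and tensor product, modulo the ideal of free modules. It has as a basis the Jordan blocks $J_1,\dots,J_{p-1}$, and it does not depend on the field of characteristic $p$. The dimension modulo $p$ is a homomorphism $\dim\colon\mathsf R_p\to\BF_p$. It is known (see \cite{Gre}, \cite{Os}) that $J_{p-1}^2=J_1$, and that
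$$J_k\longmapsto[k]=\frac{\sin(k\pi/p)}{\sin(\pi/p)}$$
is a ring homomorphism $\mathsf R_p\to\mathbb R$.

\begin{definition}
A \emph{Frobenius lift at $p$} of a fusion ring $K$ is a unital ring homomorphism $\Fr\colon K\to K\otimes\mathsf R_p$ with the following properties for each basis element $N$. The element $\Fr(N)$ has nonnegative coefficients in the basis $\{Y\otimes J_k\}$, and $(1\otimes\dim)\Fr(N)=N^p$ in $K/pK$.
\end{definition}

We come to the first main result.

\begin{theorem}\label{tfrob}
Let $V$ be a strongly rational vertex algebra over an algebraically closed field of characteristic $p>2$. Then $K(V)$ has a Frobenius lift at $p$.
\end{theorem}

\begin{proof}
For $M\in\CC$, place a copy of $M$ at each point of $G\subset\BF$, and set
$$H(M;Y)=I(M^{\otimes G};G;Y).$$
An element $a\in G$ acts on this space by sending $\psi$ to $e^{a\D}\psi$ and relabelling the points $c+a$ as $c$. Define
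$$\Fr(M)=\sum_{Y\text{ irreducible}}[Y]\otimes[H(M;Y)].$$

The space $H(M_1\oplus M_2;Y)$ is a direct sum indexed by the subsets of $G$. The group $G$ permutes the proper nonempty subsets freely, so $\Fr$ is additive. By Corollary \ref{cring}, we have $\Fr(V)=[V]\otimes J_1$ and $(1\otimes\dim)\Fr(M)=[M]^p$. It remains to prove that $\Fr$ is multiplicative.

Let $\BK=\BF(z)$. Place $M$ at the points of $G$, and place $N$ at the points of $z+G$. Let $\mathcal W$ be the space of intertwining maps over $\BK$ into $Y$. The configuration is invariant under translation by $G$, so $\mathcal W$ is a $\BK[G]$-module. We compute its class in $\mathsf R_p$ over two extensions of $\BK$.

First extend scalars to $\BF((z))$, and dilate by $1/z$. The configuration now consists of $p$ clusters $\{c/z,\ c/z+1\}$, $c\in G$, each of which carries $M\otimes N$. The group $G$ permutes these clusters. The isomorphism of Proposition \ref{pfactor}, with $t=z$, commutes with this action. Dilating back, we obtain
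\begin{equation}\label{ezero}
[\mathcal W]=[H(M\boxtimes N;Y)].
\end{equation}

Next extend scalars to $\BF((t))$ with $t=1/z$, and apply Proposition \ref{pfactor} to the two clusters $G$ and $z+G$. Every element of $\mathcal W\otimes\BF((t))$ is uniquely of the form $B\circ(\pi_1\otimes\pi_2)$, where $B$ is an intertwining map on $Z_1\otimes Z_2$ at $(0,z)$. By Lemma \ref{lfusion}, there are automorphisms $\gamma_a$ of $Z_l$ with $a\cdot\pi_l=\gamma_a\pi_l$. They induce the given actions of $G$ on
$$\Hom(Z_1,Y_1)=H(M;Y_1)\quad\text{and}\quad\Hom(Z_2,Y_2)=H(N;Y_2).$$
Relabelling the points replaces $\pi_l$ by $e^{-a\D}\gamma_a\pi_l$. By Proposition \ref{pward}, which holds at $(0,z)$ by dilation, we get
\begin{align*}
a\cdot\bigl(B\circ(\pi_1\otimes\pi_2)\bigr)
&=e^{a\D}B\circ\bigl(e^{-a\D}\gamma_a\pi_1\otimes e^{-a\D}\gamma_a\pi_2\bigr)\\
&=B\circ(\gamma_a\otimes\gamma_a)\circ(\pi_1\otimes\pi_2).
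\end{align*}
All sums here converge $t$-adically. Decomposing $Z_1$ and $Z_2$ into irreducible modules, we obtain
\begin{equation}\label{einfty}
[\mathcal W]=\sum_{Y_1,Y_2}\dim\Hom(Y_1\boxtimes Y_2,Y)\,[H(M;Y_1)]\,[H(N;Y_2)].
\end{equation}
Together, \eqref{ezero} and \eqref{einfty} say that $\Fr(M\boxtimes N)=\Fr(M)\Fr(N)$.
\end{proof}

A fusion ring has a unique character $d$ that is nonnegative on the basis, the Frobenius--Perron dimension, and $d$ is positive on the basis \cite[Proposition 3.3.6]{EGNO}. Recall the field $E(K)$ defined in \eqref{efield}.

\begin{proposition}\label{parith}
Let $K$ be a fusion ring with a Frobenius lift at an odd prime $p$, and assume that $K/pK$ is reduced. Then there is a permutation $\sigma$ of the basis such that
$$N^p\equiv\pm\,\sigma(N)\pmod p,\qquad d(\sigma N)=d(N)$$
for all basis elements $N$. Furthermore, $p$ splits completely in $E(K)$.
\end{proposition}

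\begin{proof}
Write $\Fr(N)=\sum m^N_{Y,k}\,Y\otimes J_k$. The uniqueness of $d$ gives
\begin{equation}\label{eFP}
d(N)=\sum_{Y,k}m^N_{Y,k}\,d(Y)\,[k].
\end{equation}
Let $L$ be the Galois number field generated by the values of all characters of $K$. Since $K/pK$ is reduced, $p$ is unramified in $L$. On the other hand, $p$ is totally ramified in $\BQ(\cos(2\pi/p))$. The numbers $[k]$ with $k$ odd and $1\le k\le p-2$ form a basis of this field, so they are linearly independent over $L$. As $[p-k]=[k]$, and all terms in \eqref{eFP} are nonnegative, we conclude that $m^N_{Y,k}=0$ unless $k=1$ or $k=p-1$.

It follows that
$$\phi(N)=\sum_Y(m^N_{Y,1}-m^N_{Y,p-1})\,Y$$
defines a ring endomorphism of $K$ which lifts the $p$-th power map of $K/pK$. The latter map is injective, so the matrix of $\phi$ is nonsingular. Hence there is a permutation $\sigma$ such that $\sigma(N)$ occurs in $\phi(N)$ for every $N$. By \eqref{eFP}, $d(N)\ge d(\sigma N)$. Summing over $N$ shows that equality holds for every $N$. So $\sigma(N)$ contributes the only term of \eqref{eFP}, with coefficient one, and $\phi(N)=\pm\sigma(N)$.

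Let $\mathfrak p$ be a prime of $L$ above $p$, with Frobenius automorphism $\tau$. The characters $\tau\circ d$ and $d\circ\phi$ agree modulo $\mathfrak p$. Since $K/pK$ is reduced, they are equal. Thus $\tau(d(N))=\pm d(N)$ for all $N$, and $\tau$ fixes $E(K)$ pointwise. This holds for every $\mathfrak p$ above $p$.
\end{proof}

\begin{remark}
The Fibonacci fusion ring, with $\tau^2=1+\tau$, has $E(K)=\BQ(\sqrt5)$. So it is not the fusion ring of any strongly rational vertex algebra of odd characteristic $p\equiv\pm2\pmod5$. The Fibonacci category itself can be reduced modulo every large prime. Thus Theorem \ref{tfrob} is a constraint on vertex algebras, and not on braided fusion categories.
\end{remark}

\section{Reductions of rational vertex operator algebras}

In this section, $V$ is a strongly rational vertex operator algebra over $\BC$. That is, $V$ is rational, $C_2$-cofinite and self-dual, and $V=\BC\1\oplus V_+$. Let $M^0=V,M^1,\dots,M^r$ be its irreducible modules, graded so that their lowest degree is $0$. Their lowest conformal weights $h_i$ are rational \cite{DLM}. They form a modular tensor category \cite{Hu2}, whose fusion ring we denote by $K(V)$. The ring $K(V)/pK(V)$ is reduced for all but finitely many $p$. Set $E(V)=E(K(V))$.

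Let $R\subset\BC$ be a finitely generated subring. A \emph{finitely generated $R$-form} of $V$ is a finitely generated graded vertex $R$-subalgebra $V_R$ such that $(V_R)_0=R\1$ and $V_R\otimes_R\BC=V$. For a homomorphism $R\to\BF$, set $V_\BF=V_R\otimes_R\BF$. We call $V_\BF$ \emph{simple} if it has no nonzero proper graded ideal.

\begin{theorem}\label{tmain}
Let $V_R$ be a finitely generated $R$-form of $V$. There is a nonzero $\delta\in R$ such that the following holds for every homomorphism from $R[1/\delta]$ to an algebraically closed field $\BF$ of prime characteristic $p$.
\begin{enumerate}
\item[(i)] $V_\BF$ is simple if and only if it is rational. In that case it is strongly rational, with fusion ring $K(V)$.
\item[(ii)] If $V_\BF$ is simple, then $p$ splits completely in $E(V)$.
\end{enumerate}
\end{theorem}

Since $V_\BF$ is generated by its one-dimensional subspace of degree zero, rationality implies simplicity. So we assume from now on that $V_\BF$ is simple.

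Let $R'\subset\BC$ be a finitely generated ring containing $R$. For a suitable $\delta$, every homomorphism $R[1/\delta]\to\BF$ extends to $R'$ \cite[Proposition 5.23]{AM}. The reduction of $R'V_R$ is a nonzero graded quotient of $V_\BF$, so it equals $V_\BF$. We may therefore enlarge $R$ by finitely many elements. In particular, we may exclude finitely many primes. We assume that $p$ is odd, that $K(V)/pK(V)$ is reduced, and that all $h_i$ lie in $\BZ_{(p)}$. We also arrange the following three properties.

\medskip
\noindent(a) \emph{$V_R$ has finitely generated homogeneous components and is $C_2$-cofinite. It is stable under the coefficients of $U(\rho)$. The invariant form with $(\1,\1)=1$ takes values in $R$ on $V_R$.}

Indeed, choose a homogeneous basis $\{u^i\}$ of $V_1+\cdots+V_h$, where $V_n\subset C_2(V)$ for $n>h$. The monomials $u^{i_1}_{-n_1}\cdots u^{i_s}_{-n_s}\1$ with all $n_j\ge1$ span $V$. Put into $R$ the coefficients that express the finitely many nonzero products $u^i_nu^j$, $n\ge0$, in these monomials. By the usual straightening argument (induction on $\sum_j\wt u^{i_j}$), the $R$-span of the monomials is a vertex subalgebra. After a further enlargement it equals $V_R$, as both are finitely generated.

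Modulo $C_2(V_R)$, this algebra is commutative and generated by the $u^i$, so $C_2$-cofiniteness amounts to finitely many relations. Stability under $U(\rho)$ is a finite condition on the $u^i$, and it extends to $V_R$ by \eqref{ehuang}. The adjoints of the modes then preserve $V_R$, so the form takes values in $R$.

\medskip
\noindent(b) Fix an integer $b\ge\max|h_i-h_j|$. \emph{The algebras of degree zero endomorphisms
$$\mathcal A_0=\End(P_0),\qquad\mathcal A_b=\End(P_0\oplus\cdots\oplus P_b)$$
are products of matrix algebras over $R$.}

These algebras are finite over $R$ by Lemma \ref{lfinite}, and they commute with base change. Over $\BC$ they are semisimple, so (b) holds after enlarging $R$.

Primitive idempotents of $\mathcal A_0$ cut out summands $P^i$ of $P_0$ with $P^i\otimes\BC=M^i$. The module $P^i\otimes\BF$ is generated by its degree zero part, which is a simple $\mathcal A_0\otimes\BF$-module. So it has a unique irreducible graded quotient $Y^i$. Up to a shift of grading, the $Y^i$ are all the irreducible $\BN$-graded $V_\BF$-modules.

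\medskip
\noindent(c) \emph{For all $i,j,k$, the coinvariants of $P^i\otimes P^j\otimes P^k$ at $(0,1,\infty)$ form a free $R$-module.}

Here the coinvariants are the quotient by the action of all sections regular outside the three points. They commute with base change, and they are finitely generated by the proof of Lemma \ref{lbounded}. So they become free after inverting an element of $R$.

\medskip
Extend $R\to\BF$ to a valuation ring $\CO\subset\BC$ whose maximal ideal is the kernel \cite[Theorem 5.21]{AM}. Set $V_\CO=\CO V_R$. Its homogeneous components are free, and $V_\CO\otimes\BF=V_\BF$. The radical of the invariant form on $V_\BF$ is a proper graded ideal, so it is zero. Hence the form on $V_\CO$ is unimodular, and $V_\BF$ is quasi-conformal, self-dual and $C_2$-cofinite.

Modulo $p$, the operator $L(0)$ detects degrees only modulo $p$. The next lemma uses unimodularity to recover them exactly. We write $o(T)$ for the part of $Y(T,1)$ that preserves degrees.

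\begin{lemma}\label{linner}
For each $k\ge1$ there is $T\in V_\CO[[\epsilon]]$ with the following properties. On every $\BN$-graded $V_\CO$-module, the operator $C=(1+\epsilon)^{\deg}\,o(T)$ commutes with all modes acting between degrees less than $k$. On $M^i_0$ it is the scalar $(1+\epsilon)^{-h_i}$.
\end{lemma}

\begin{proof}
Set
$$\chi(z)=(1-z)^{1-2k}\sum_{j<k}\binom{2k-1}{j}(-z)^j,\qquad g(z)=z\bigl(1+\epsilon\chi(z)\bigr).$$
The only pole of $\chi$ is at $z=1$. We have $\chi=1+O(z^k)$ at $0$, and $\chi=O(z^{-k})$ at $\infty$. In the coordinate $s=z/(1-z)$, the substitution $g$ becomes
$$\widetilde g(s)=\frac{s(1+\epsilon\chi)}{1-\epsilon s\chi}\in s\,\BZ[s][[\epsilon]].$$
Modulo each power of $\epsilon$ this is a polynomial congruent to $s$ modulo $\epsilon$. So $U(\widetilde g)^{-1}$ lowers degrees by a bounded amount modulo each power of $\epsilon$. By unimodularity, there is a vector $T^\infty\in V_\CO[[\epsilon]]$ such that
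$$(v,T^\infty)=(U(\widetilde g)^{-1}v,\1)\qquad\text{for }v\in V_\CO.$$

The invariant form is a conformal block at the points $s=0$ and $s=\infty$. Let $\xi$ be a section regular outside $s=0$. By \eqref{ehuang},
$$((g_*\xi)v,T^\infty)=(\xi\,U(\widetilde g)^{-1}v,\1)=0.$$
Hence $g_*\xi$, acting at $s=\infty$, kills $T^\infty$. By continuity, the same is true for every $\xi$ that is regular at $s=\infty$, which is the point $z=1$. Let $T$ be the vector $T^\infty$ rewritten from the local coordinate $1/s$ to the local coordinate $z-1$. Then $T\equiv\1$ modulo $\epsilon$.

Let $\xi=u\otimes z^ndz$, and let $e$ be the degree of $u_n$. The section $g_*\xi$ kills $T$ at $z=1$. So the Jacobi identity gives
$$(g_*\xi)_\infty\,Y(T,1)=Y(T,1)\,(g_*\xi)_0,$$
where the subscripts denote the expansions at $\infty$ and at $0$. At $0$ we have $g=(1+\epsilon)z+O(z^{k+1})$. Therefore $(g_*\xi)_0$ is $(1+\epsilon)^eu_n$ plus modes of degree at most $e-k$. Similarly, $(g_*\xi)_\infty$ is $u_n$ plus modes of degree at least $e+k$. These correction terms do not contribute to the component from degree $j$ to degree $j+e$ when $j$ and $j+e$ are less than $k$. There we get $u_n\,o(T)=(1+\epsilon)^e\,o(T)\,u_n$, which is the first assertion.

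For the second assertion we work over $\BC$. Let $\omega$ be the conformal vector, and let $\eta=(\partial_\epsilon g)\circ g^{-1}$. As $L(1)\omega=0$, the section $\omega\otimes\eta\,dz$ transforms under M\"obius maps like the vector field $\eta\,\partial_z$. Differentiating the definition of $T^\infty$ shows that $\partial_\epsilon T$ is obtained by applying this section to $T$ at $z=1$. Now $\eta=z/(1+\epsilon)+O(z^2)$ at $0$, and $\eta=O(z^{1-k})$ at $\infty$. By the Jacobi identity, on $M^i_0$ we have
$$\partial_\epsilon\,o(T)=-\frac{h_i}{1+\epsilon}\,o(T).$$
Since $o(T)=1$ at $\epsilon=0$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
We first prove that $V_\BF$ is rational. It suffices to consider a finitely generated $\BN$-graded module $W$, whose homogeneous subspaces are finite-dimensional by Lemma \ref{lfinite}.

Take an irreducible subquotient of $W$, say $Y^i$ with lowest degree $j<k$. By Lemma \ref{linner} and (b), the operator $C$ acts on it, in degrees less than $k$, by the scalar $(1+\epsilon)^{j-h_i}$. This series in $\BF[[\epsilon]]$ determines the number $\alpha=j-h_i\in\BZ_{(p)}$. On each $W_n$ with $n<k$, the coefficients of $C$ are linear combinations of modes, so they commute with one another. Their joint generalized eigenspaces decompose $\bigoplus_{n<k}W_n$ according to the value of $\alpha$. This decomposition is characterized by the irreducible subquotients, so it is compatible with increasing $k$. We obtain a decomposition of modules $W=\bigoplus_\alpha W^\alpha$.

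The irreducible subquotients of $W^\alpha$ are among the finitely many modules $Y^i$ with lowest degree $h_i+\alpha$. So $W^\alpha$ has finite length. After a shift of grading, all these lowest degrees lie in $[0,b]$.

Consider a graded extension $0\to Y\to X\to\widetilde Y\to0$ of two such irreducible modules. The space $\bigoplus_{n\le b}X_n$ is a module over the semisimple algebra $\mathcal A_b\otimes\BF$. So $\bigoplus_{n\le b}Y_n$ has a complement in it. Take a vector of this complement that lifts a nonzero vector of lowest degree of $\widetilde Y$. The submodule that it generates meets $Y$ trivially in degrees at most $b$, hence meets $Y$ trivially. So the extension splits. Thus $W$ is completely reducible, and $V_\BF$ is strongly rational.

By complete reducibility, $P^i\otimes\BF=Y^i$. By (c), the spaces of three-point blocks have the same dimensions over $\BF$ and over $\BC$. These dimensions determine both the contragredients and the fusion rules. So $K(V_\BF)=K(V)$, which proves (i). Part (ii) now follows from Theorem \ref{tfrob} and Proposition \ref{parith}.
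\end{proof}

The Chebotarev density theorem gives the following consequence.

\begin{corollary}\label{cDR}
Let $V$ be a strongly rational vertex operator algebra which is not weakly integral, and let $V_R$ be a finitely generated $R$-form. Then there is a set of primes $p$ of density at least $\frac12$ for which $V_R$ has a reduction in characteristic $p$ that is neither simple nor rational. If $R$ lies in a number field, the set can be chosen so that this holds for every reduction in characteristic $p$.
\end{corollary}

\begin{remark}
Consider the unitary Virasoro vertex operator algebra of central charge $1-6/m(m+1)$, where $m\ge3$. The field $E(V)$ contains $\cos(2\pi/m)$ and $\cos(2\pi/(m+1))$. Both numbers are rational only for $m=3$. So $L(\frac12,0)$, the example on which the expectation in \cite{DR2} was based, is the only member of this series that is weakly integral.
\end{remark}

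\section{Braided fusion categories with finite braid group images}

The proof of Theorem \ref{tfrob} uses only the fact that conformal blocks can be placed at configurations in characteristic $p$. Finite monodromy gives another way to do this, and it leads to the following result in characteristic zero.

\begin{theorem}\label{tF}
Let $\mathcal B$ be a braided fusion category over $\BC$, and let $X$ be the direct sum of its simple objects. Suppose that the pure braid group on three strands has finite image in $\mathrm{Aut}(X^{\otimes3})$. Then $d(N)^2\in\BZ$ for every simple object $N$. In particular, a braided fusion category with property F is weakly integral.
\end{theorem}

Let $K$ be the fusion ring of $\mathcal B$. The associativity and braiding matrices, together with their inverses, have entries in a finitely generated ring. So for all large $p$ we can reduce them to a finite field $k$ of characteristic $p$. This gives a semisimple braided monoidal category $\mathcal B_k$ with the same fusion ring.

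We take $p$ odd and so large that $K/pK$ is reduced and $p$ does not divide the order of the given image. By naturality, the pure braid group acts on the tensor product of any three objects of $\mathcal B_k$ through a group of order prime to $p$. Fix an integer $e$ prime to $p$ which is a multiple of the orders of all double braidings. A full twist is a product of commuting double braidings, so its order also divides $e$.

Let $\Conf_n$ be the scheme of $n$ distinct ordered points of the affine line, and let $Q_n$ be its quotient by translations. Given objects $X_1,\dots,X_n,Y$ of $\mathcal B_k$, the braiding defines a local system
$$\CL(X_1,\dots,X_n;Y)$$
on $Q_n(\BC)$ with stalk $\Hom(X_1\otimes\cdots\otimes X_n,Y)$. These local systems are compatible with permutations of the points. As $k$ is finite, they are \'etale local systems.

We shall use their behavior under cabling. Divide the objects into clusters $X^1,\dots,X^r$ of sizes $n_1,\dots,n_r$. Let $\mathcal P$ be the open subscheme of
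$$Q_r\times\Bigl(\prod_l\Conf_{n_l}\Bigr)\big/\mathbb G_a\times\mathbb A^1$$
consisting of the triples $(b,a,s)$ for which the points $b_l+s^ea^l_i$ belonging to different clusters are distinct. Here $\mathbb G_a$ translates all clusters simultaneously. For $s\ne0$, these points define a map to $Q_n$.

Over $\BC$, the monodromy around $s=0$ is the $e$-th power of a product of commuting full twists, so it is trivial. Hence the pullback of $\CL$ extends to $\mathcal P$. By the hexagon axioms and naturality, its restriction to $s=0$ is
\begin{equation}\label{ecable}
\bigoplus_{Z_1,\dots,Z_r\text{ simple}}\CL(Z_1,\dots,Z_r;Y)\otimes\bigotimes_l\CL(X^l;Z_l),
\end{equation}
compatibly with permutations.

Identify $\BC$ with $\overline{\BQ}_p$. Let $\CO$ denote the ring of integers of a sufficiently large finite extension of the maximal unramified extension of $\BQ_p$. Besides purity of the branch locus, we use three facts about covers of pointed curves.
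\begin{enumerate}
\item[(1)] A Galois cover of the line branched at $0,1,\infty$, with group of order prime to $p$, extends to a tame cover over $\CO$ \cite[Exp.~XIII]{SGA1}.
\item[(2)] For a smooth proper pointed curve over a strictly henselian ring, the tame covers are the same as those of the geometric closed fibre \cite[Exp.~XIII]{SGA1}.
\item[(3)] A tame admissible cover of a stable pointed curve extends uniquely along a deformation of the curve over a complete local ring, once suitable roots of the smoothing parameters of the nodes are chosen \cite{We}. Here only the ramification indices, and not the order of the group, need be prime to $p$.
\end{enumerate}

\begin{lemma}\label{lgood}
Every local system $\CL(X_1,\dots,X_n;Y)$ extends to an \'etale local system on $Q_n$ over $\CO$.
\end{lemma}

\begin{proof}
For $n=2$, the monodromy on $Q_2=\mathbb G_m$ has order prime to $p$, and the assertion is clear. Assume it for all tuples of at most $n$ objects, and let $\CL$ be one of the local systems on $Q_{n+1}$. The fibre of $Q_{n+1}\to Q_n$ is the line punctured at $x_1,\dots,x_n,\infty$. The restriction of $\CL$ to a geometric fibre determines a Galois cover of this curve.

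Let the curve degenerate to the stable chain of three-pointed lines given by
$$|x_2-x_1|\ll|x_3-x_1|\ll\cdots\ll|x_n-x_1|.$$
The cover degenerates to an admissible cover. On the component that contains $x_j$, where $2\le j\le n$, its monodromy is given by pure braids on the three objects
$$X_1\otimes\cdots\otimes X_{j-1},\qquad X_j,\qquad X_{n+1}.$$
So each component of the admissible cover is Galois with a group of order prime to $p$. By (1), the admissible cover extends over $\CO$.

By (3), it then extends over the universal deformation of the chain, with base $\widehat\CO[[\tau_1,\dots,\tau_{n-2}]]$, where the $\tau_i^e$ are the smoothing parameters. By the uniqueness in (3), applied in characteristic zero, the geometric generic fibre of this extension is our original cover. Now localize at the uniformizer of $\CO$. This shows that our cover has good tame reduction over a valuation ring lying above the generic point of the special fibre.

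Let $S$ be the strict henselization of $Q_n$ at the generic point of its special fibre. Let $F$ be the fraction field of $S$, and let $C_S$ be the punctured line over $S$. By (2), there is a tame local system $\CL'$ on $C_S$ that is isomorphic to $\CL$ on $C_{\overline F}$.

Use the tangential base point $s=0$, where $x_{n+1}=x_n+s^e$, to write
$$\pi_1(C_F)=\pi_1(C_{\overline F})\rtimes\mathrm{Gal}(\overline F/F).$$
The Galois group acts trivially on the stalk of $\CL'$. Indeed, after the substitution $x_{n+1}=x_n+s^e$, the local system $\CL'$ extends across $s=0$ over $S$. The Galois group also acts trivially on the stalk of $\CL$, by \eqref{ecable} and the induction hypothesis. Hence $\CL\cong\CL'$ on $C_F$.

It follows that $\CL$ is unramified at the generic point of the special fibre of $Q_{n+1}$. The lemma now follows from purity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tF}]
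The schemes involved are regular. So the extensions in Lemma \ref{lgood} are unique, and every morphism between the local systems extends. By purity, the pullback of $\CL$ extends to all of $\mathcal P$ over $\CO$. Its restriction to $s=0$ is still given by \eqref{ecable}, compatibly with permutations. We now pass to the special fibres.

The configuration $G=\BF_p$ is a point of $Q_p(\overline{\BF}_p)$, and it is fixed by the cyclic permutations. So the stalk $H(M;Y)$ of $\CL(M,\dots,M;Y)$ at this point is a $k[G]$-module. Its dimension is the multiplicity of $Y$ in $M^{\otimes p}$. Set
$$\Fr(M)=\sum_Y[Y]\otimes[H(M;Y)].$$
As in the proof of Theorem \ref{tfrob}, this map is additive and unital, and it lifts the $p$-th power map.

Consider the local system on $Q_{2p}$ with $p$ copies of $M$ and $p$ copies of $N$. The configurations $(\alpha G,\ \beta+\alpha G)$ form a connected surface, which is fixed pointwise by the simultaneous cyclic permutations. So the $G$-modules given by the stalks along this surface are all isomorphic. Call their class $[\mathcal W]$.

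We compute $[\mathcal W]$ along two connected curves of $G$-fixed points in the schemes $\mathcal P$. Each has parameter $s$, passes through $s=0$, and maps into the surface for $s\ne0$.
\begin{itemize}
\item Take $p$ clusters, with $b=G$ and $a^l=(0,1)$ for all $l$. At $s=0$, formula \eqref{ecable} gives $[\mathcal W]=[H(M\otimes N;Y)]$.
\item Take two clusters, with $b=(0,1)$ and $a^1=a^2=G$. At $s=0$, it gives
$$[\mathcal W]=\sum_{Y_1,Y_2}\dim\Hom(Y_1\otimes Y_2,Y)\,[H(M;Y_1)]\,[H(N;Y_2)].$$
\end{itemize}
Thus $\Fr$ is multiplicative, and it is a Frobenius lift of $K$ at $p$.

By Proposition \ref{parith}, all sufficiently large primes split completely in $E(K)$. Hence $E(K)=\BQ$. The numbers $d(N)^2$ are algebraic integers, so they lie in $\BZ$.
\end{proof}

\begin{remark}
For a strongly rational vertex operator algebra, we have shown that weak integrality follows from each of two conditions: finiteness of the monodromy of the four-point conformal blocks, and simplicity of the reductions modulo almost all primes. We do not know whether weak integrality implies either condition.
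\end{remark}

\end{document}
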